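\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\let\epsilon=\varepsilon
\let\phi=\varphi
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{A proof of the Karlsson--Nussbaum conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the orbits of a fixed point free nonexpansive mapping on a finite dimensional Hilbert's metric space accumulate in a single face of the boundary, as conjectured by Karlsson and Nussbaum. The argument works on any closed cone with nonempty interior in a normed space: with no compactness assumption, one nonzero positive functional vanishes at all boundary accumulation points of all orbits. We obtain the corresponding result for Thompson's metric, and we disprove a conjecture of Lemmens, Lins, Nussbaum and Wortel on the growth of orbits of order-preserving homogeneous mappings.
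\end{abstract}

\section{Introduction}

By the theorem of Denjoy and Wolff, the iterates of a holomorphic self-mapping of the unit disc without fixed points converge to a point of the unit circle. Beardon \cite{Bea} showed that this is a metric phenomenon. It persists in suitably curved metric spaces $(Y,d)$ for mappings $f\colon Y\to Y$ that are \emph{nonexpansive}, meaning that $d(f(x),f(y))\leq d(x,y)$ for all $x,y\in Y$.

Among Beardon's examples are Hilbert's metric spaces. If $D\subseteq\R^n$ is bounded, open and convex, \emph{Hilbert's metric} on $D$ is
\[
\delta(x,y):=\log\frac{|x'-y|\,|y'-x|}{|x'-x|\,|y'-y|},
\]
where the line through the distinct points $x$ and $y$ meets $\partial D$ in $x'$ and $y'$, in the order $x',x,y,y'$. We write $\omega(x;f)$ for the set of limits, in the norm topology, of subsequences of the orbit $(f^k(x))_k$. When $D$ is not strictly convex, this set can be large. Karlsson and Nussbaum proposed the following substitute for convergence; see \cite{Ka2,Nu2}.

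\begin{conjecture}\label{con:KN}
If $f\colon D\to D$ is nonexpansive under $\delta$ and has no fixed point, then some convex subset of $\partial D$ contains $\omega(x;f)$ for every $x\in D$.
\end{conjecture}

The conjecture was proved for strictly convex domains by Beardon \cite{Bea}, and for polytopes and planar domains by Lins \cite{Li1,Li2}. For general $D$, Karlsson and Noskov \cite{KN} showed that the accumulation points lie in a star-shaped subset of $\partial D$. The conjecture is also known when the orbits escape at a positive linear rate or monotonically \cite{Ka1,Ka2}, when $\delta(f^k(x),f^{k+1}(x))\to0$ \cite{Nu2}, and when $f$ comes from a linear mapping \cite{LiN}. More recent work on the problem includes \cite{Hu,HW}.

The work closest to ours is that of Lemmens, Lins, Nussbaum and Wortel \cite{LLNW}. They consider those $f$ that are obtained by rescaling an order-preserving homogeneous mapping $g$, of spectral radius one, on the interior of a cone. They prove Conjecture \ref{con:KN} for such $f$, provided that an orbit of $g$ is either bounded or tends to infinity in norm \cite[Theorem 1.2]{LLNW}. We remove both restrictions.

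\begin{theorem}\label{thm:KN}
Conjecture \ref{con:KN} holds for every bounded open convex set $D\subseteq \R^n$.
\end{theorem}

The conclusion is best possible, since Lins \cite{Li1} showed that any convex subset of the boundary of a simplex is contained in $\omega(x;f)$ for a suitable $f$.

Theorem \ref{thm:KN} is a special case of a result that does not depend on the dimension. Let $C$ be a closed cone with nonempty interior $C^\circ$ in a normed space, and let $C^*$ be its dual cone. A \emph{section} of $C^\circ$ is a subset $\Sigma\subseteq C^\circ$ that meets each ray in $C^\circ$ exactly once. Every section carries Hilbert's metric $\delta_C$, and $C^\circ$ carries Thompson's metric $d_C$. Both are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:H}
Let $C$ be a closed cone with nonempty interior in a normed space, and let $\Sigma$ be a section of $C^\circ$. If $f\colon\Sigma\to\Sigma$ is nonexpansive under $\delta_C$, then there exists $\phi\in C^*\setminus\{0\}$ such that
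\[
\omega(x;f)\cap\partial C\subseteq\ker\phi\qquad\text{for all }x\in\Sigma.
\]
\end{theorem}

For Thompson's metric, a Denjoy--Wolff theorem was proved in \cite[Theorem 1.3 and Section 3]{LLNW} for mappings having an orbit with compact closure. We show that a single convergent subsequence suffices, and we obtain a stronger conclusion.

\begin{theorem}\label{thm:T}
Let $C$ be a closed cone with nonempty interior in a normed space, and let $f\colon C^\circ\to C^\circ$ be nonexpansive under $d_C$. If $\omega(u;f)\cap\partial C\neq\emptyset$ for some $u\in C^\circ$, then there exists $\phi\in C^*\setminus\{0\}$ such that
\[
\lim_{k\to\infty}\phi(f^k(x))=0\qquad\text{for all }x\in C^\circ.
\]
\end{theorem}

Nussbaum \cite[Conjectures 4.21 and 4.23]{Nu2} proposed infinite dimensional versions of Conjecture \ref{con:KN} for the two metrics. Theorems \ref{thm:H} and \ref{thm:T} place all accumulation points in one convex subset of $\partial C$ as soon as it is known that orbits do not accumulate in $C^\circ$. Compactness is needed only for that preliminary step; see Corollaries \ref{cor:T} and \ref{cor:H}.

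The new ingredient is an inequality for triples of points, proved in Section \ref{sec:three}. Hilbert's metric is the sum of the Funk metric and its reverse, and a nonexpansive mapping need not respect the two summands. We show that the Funk length of a triangle, traversed in the longer of its two directions, nevertheless increases by at most $\log 27$. In Section \ref{sec:H} we place two vertices far out on an orbit. This controls the Funk horofunction of one vertex added to the reverse Funk horofunction of the other, which rules out accumulation at incompatible faces.

Theorem \ref{thm:T} is proved in Section \ref{sec:T}. In Section \ref{sec:ex} we show that the growth hypothesis in \cite[Theorem 1.2]{LLNW}, conjectured there to hold automatically, can fail in dimension three.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X\neq\{0\}$ is a real normed space and $C\subseteq X$ is a closed cone with nonempty interior. Thus $C$ is convex, $\lambda C\subseteq C$ for $\lambda\geq0$, and $C\cap(-C)=\{0\}$. We write $x\leq y$ if $y-x\in C$, and $C^*$ denotes the set of continuous linear functionals that are nonnegative on $C$. For $x\in X$ and $y\in C^\circ$ put
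\[
M(x/y):=\inf\{\beta\in\R\colon x\leq\beta y\}.
\]
The infimum is attained, and the function $M(\cdot/y)$ is sublinear, order-preserving and positive on $C\setminus\{0\}$. Moreover,
\begin{equation}\label{eq:tri}
M(x/z)\leq M(x/y)M(y/z)\qquad\text{for }x\in C\text{ and }y,z\in C^\circ.
\end{equation}
For $x,y\in C^\circ$, Hilbert's and Thompson's metrics are given by
\[
\delta_C(x,y):=\log\big(M(x/y)M(y/x)\big),\qquad d_C(x,y):=\log\max\{M(x/y),M(y/x)\}.
\]
The former depends only on the rays through $x$ and $y$, and $\delta_C\leq 2d_C$. If $C$ is the cone generated by $\overline D\times\{1\}$, then $\delta_C$ agrees with $\delta$ on the section $D\times\{1\}$; see \cite[Chapter 2]{LN}.

Fix $u\in C^\circ$. The norm $\|x\|_u:=\inf\{\lambda\geq 0\colon-\lambda u\leq x\leq\lambda u\}$ is bounded by a multiple of $\|x\|$, and it equals $M(x/u)$ for $x\in C$. It follows that $d_C(y_i,y)\to0$ whenever $y_i\to y\in C^\circ$ in norm. In contrast,
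\begin{equation}\label{eq:blow}
M(u/y_i)\to\infty\qquad\text{if }y_i\in C^\circ\text{ and }y_i\to\xi\in\partial C.
\end{equation}
Indeed, if $u\leq\beta y_i$ along a subsequence, then $u\leq\beta\xi$, and so $\xi\in C^\circ$.

For $y\in C^\circ$ define
\[
p_y(x):=\frac{M(x/y)}{M(u/y)}\qquad\text{for }x\in X.
\]
The limits of the functions $\log p_y$ are the Funk horofunctions studied in \cite{Wa} and \cite{LLNW}.

\begin{lemma}\label{lem:p}
For $y,z\in C^\circ$ the following hold.
\begin{enumerate}[(i)]
\item The function $p_y$ is sublinear and order-preserving, and $p_y(u)=1$.
\item $|p_y(x)-p_y(x')|\leq\|x-x'\|_u$ for all $x,x'\in X$.
\item $p_y(x)\leq e^{\delta_C(y,z)}p_z(x)$ for all $x\in C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is clear, and (ii) follows from (i) and $x\leq x'+\|x-x'\|_u\,u$. For (iii), combine $M(x/y)\leq M(x/z)M(z/y)$ with $M(u/z)\leq M(u/y)M(y/z)$.
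\end{proof}

Let $f$ be nonexpansive on a metric space $(Y,d)$, let $u\in Y$, and put $a_n:=d(u,f^n(u))$. Then
\begin{equation}\label{eq:a}
d(f^m(u),f^n(u))\leq a_{|m-n|}.
\end{equation}
In particular $(a_n)_n$ is subadditive, so the \emph{escape rate} $\rho:=\lim_n a_n/n$ exists. The case $\rho>0$ will be handled by an argument of Karlsson \cite{Ka1}.

\begin{lemma}\label{lem:record}
If $\rho>0$, there is an infinite set $\mathcal N\subseteq\mathbb N$ such that
\[
d(f^k(u),f^n(u))\leq a_n-\rho k/2\qquad\text{for all }n\in\mathcal N\text{ and }0\leq k\leq n.
\]
\end{lemma}
\begin{proof}
The sequence $b_n:=a_n-\rho n/2$ tends to infinity, so there are infinitely many $n$ with $b_n=\max_{m\leq n}b_m$. For these $n$ we have $a_{n-k}\leq a_n-\rho k/2$. Now use (\ref{eq:a}).
\end{proof}

We end this section with the standard way of keeping accumulation points out of $C^\circ$; compare \cite{Nu1,Nu2} and \cite[Section 3]{LLNW}. It relies on the following result \cite{Ca}.

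\begin{theorem}[Ca\l ka]
Let $f$ be nonexpansive on a metric space whose bounded subsets are totally bounded. If an orbit of $f$ has a bounded subsequence, then that orbit is bounded.
\end{theorem}

Let $(Y,d)$ be either $(C^\circ,d_C)$, or $(\Sigma,\delta_C)$ for a section $\Sigma$. We call a subset of $\Sigma$ convex if the union of the open rays through its points is convex. In both cases the closed balls of $Y$ are convex. We say that $f\colon Y\to Y$ has the \emph{fixed point property} if it has a fixed point in every nonempty, closed, bounded, convex subset of $(Y,d)$ that it maps into itself.

\begin{lemma}\label{lem:escape}
Let $f\colon Y\to Y$ be nonexpansive and fixed point free. Suppose that
\begin{enumerate}[(a)]
\item $X$ is finite dimensional, or
\item $f$ has the fixed point property, and some orbit of $f$ has compact closure in the norm topology; if $Y=\Sigma$, suppose also that this closure does not contain $0$.
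\end{enumerate}
Then $\omega(x;f)\subseteq\partial C$ for all $x\in Y$.
\end{lemma}
\begin{proof}
In both cases $f$ has the fixed point property, and there is an orbit $\mathcal O=\{f^n(u)\colon n\geq0\}$ whose $d$-bounded subsets are totally bounded. In case (a) this follows from Brouwer's theorem and the compactness of closed balls. In case (b), a $d$-bounded sequence in $\mathcal O$ has a subsequence converging in norm. Its limit dominates a positive multiple of $u$, so it lies in $C^\circ$, and the subsequence is $d$-Cauchy.

If $\mathcal O$ had finite diameter $R$, then $\{y\in Y\colon\limsup_n d(y,f^n(u))\leq R\}$ would be nonempty, closed, bounded, convex and invariant, and $f$ would have a fixed point. So $\mathcal O$ is unbounded, and Ca\l ka's theorem, applied to $\mathcal O$, gives $d(u,f^n(u))\to\infty$. Hence $d(u,f^n(x))\to\infty$ for every $x\in Y$, and no subsequence of $(f^n(x))_n$ converges to a point of $C^\circ$.
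\end{proof}

The condition on $0$ in (b) is automatic when $\Sigma$ is a level set of the norm or of a continuous linear functional.

\section{A Denjoy--Wolff theorem for Thompson's metric}\label{sec:T}

In this section we prove Theorem \ref{thm:T}. As in \cite[Section 3]{LLNW}, we compare functionals attached to different shifts of a convergent subsequence. The difference is that we start from an arbitrary convergent subsequence, and find suitable times at a bounded distance from it.

\begin{proof}[Proof of Theorem \ref{thm:T}]
Write $x_n:=f^n(u)$, $a_n:=d_C(u,x_n)$ and $p_n:=p_{x_n}$, and let $x_{k_i}\to\xi\in\partial C$. Let $\mathcal P$ be the set of sublinear order-preserving functions $p\colon X\to\R$ with $p(u)=1$. Such functions satisfy $|p(x)|\leq\|x\|_u$, so $\mathcal P$ is compact in the topology of pointwise convergence.

It suffices to find $p\in\mathcal P$ with $p(x_n)\to0$. Indeed, the Hahn--Banach theorem then gives a linear functional $\phi\leq p$ with $\phi(u)=1$. It is continuous, and it is positive because $\phi(-x)\leq p(-x)\leq0$ for $x\in C$. For $x\in C^\circ$ we get
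\[
0\leq\phi(f^n(x))\leq e^{d_C(x,u)}\phi(x_n)\leq e^{d_C(x,u)}p(x_n)\to0.
\]

Suppose first that $\rho>0$, and let $\mathcal N$ be as in Lemma \ref{lem:record}. As $(M(x_{k_i}/u))_i$ is bounded, we can fix $\ell$ with $\log M(x_\ell/u)<\rho \ell/2$. For $n\in\mathcal N$ with $n\geq \ell$,
\[
\log M(x_n/u)\leq d_C(x_n,x_\ell)+\log M(x_\ell/u)<a_n,
\]
so that $a_n=\log M(u/x_n)$. For these $n$ and all $k\leq n$ it follows that
\[
\log p_n(x_k)\leq d_C(x_k,x_n)-a_n\leq-\rho k/2.
\]
Any cluster point $p$ of $(p_n)_{n\in\mathcal N}$ therefore satisfies $p(x_k)\to0$.

Now suppose that $\rho=0$, and fix $N\geq1$. Choose an integer $Q\geq 1$ such that $a_s\leq Q$ for all $s\leq QN$. We claim that for each large $i$ there is an integer $n_i\in[k_i-QN,k_i]$ with
\begin{equation}\label{eq:almost}
a_{n_i-j}\leq a_{n_i}+1\qquad\text{for }0\leq j\leq N.
\end{equation}
If not, we can start at $k_i$ and take $Q$ steps backwards, each of length at most $N$ and each increasing $a_n$ by more than $1$. We arrive at $n\in[k_i-QN,k_i]$ with $a_n>a_{k_i}+Q$. But (\ref{eq:a}) gives $a_n\leq a_{k_i}+a_{k_i-n}\leq a_{k_i}+Q$. This proves the claim.

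Fix $l\geq0$ and $0\leq j\leq N$, and put $m_i:=n_i-j$. By (\ref{eq:a}) the distances $d_C(x_{m_i},x_{k_i})$ are bounded. Hence $M(x_{m_i}/x_l)$ is bounded, while $M(x_l/x_{m_i})\to\infty$ by (\ref{eq:blow}). The same holds with $u$ in place of $x_l$, so for large $i$,
\[
d_C(x_l,x_{m_i})-a_{m_i}=\log p_{m_i}(x_l).
\]
Taking $j=0$ shows also that $a_{n_i}=\log M(u/x_{n_i})$ for large $i$. Using (\ref{eq:almost}) we obtain
\begin{equation}\label{eq:shift}
\log p_{n_i}(x_{l+j})\leq d_C(x_{l+j},x_{n_i})-a_{n_i}\leq d_C(x_l,x_{m_i})-a_{m_i}+1=\log p_{m_i}(x_l)+1.
\end{equation}
By Lemma \ref{lem:p}(ii) and (\ref{eq:blow}),
\[
p_{k_i}(\xi)\leq\frac1{M(u/x_{k_i})}+\|x_{k_i}-\xi\|_u\to0,
\]
and so $p_{m_i}(\xi)\to0$ by Lemma \ref{lem:p}(iii). Thus $\limsup_i p_{m_i}(x_l)\leq\|x_l-\xi\|_u$. It follows from (\ref{eq:shift}) that any cluster point $p^N\in\mathcal P$ of $(p_{n_i})_i$ satisfies
\[
p^N(x_{l+j})\leq e\,\|x_l-\xi\|_u\qquad\text{for all }l\geq0\text{ and }0\leq j\leq N.
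\]
A cluster point $p$ of $(p^N)_N$ satisfies this inequality for all $l,j\geq0$. Taking $l=k_i$ with $i$ large, we conclude that $p(x_n)\to0$.
\end{proof}

\begin{corollary}\label{cor:T}
Let $f\colon C^\circ\to C^\circ$ be fixed point free and nonexpansive under $d_C$, and suppose that (a) or (b) of Lemma \ref{lem:escape} holds. Then some convex subset of $\partial C$ contains $\omega(x;f)$ for all $x\in C^\circ$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:escape} all accumulation points lie in $\partial C$. If there are any, Theorem \ref{thm:T} places them in $C\cap\ker\phi$, which is a convex subset of $\partial C$.
\end{proof}

Case (b) recovers the result of \cite[Section 3]{LLNW}. Case (a) is \cite[Theorem 1.3]{LLNW} without the assumption that an orbit is bounded in norm.

\section{A three point inequality for Hilbert's metric}\label{sec:three}

For $x,y,z\in C^\circ$ let
\[
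\tau(x,y,z):=\log\big(M(x/y)M(y/z)M(z/x)\big)
\]
be the Funk length of the oriented triangle with vertices $x,y,z$, and put
\[
T(x,y,z):=\max\{\tau(x,y,z),\tau(x,z,y)\}.
\]
Both quantities depend only on the three rays, and $T$ is symmetric. By (\ref{eq:tri}),
\[
\tau(x,y,z)-\tau(x,y',z)\leq\log M(y'/y)+\log M(y/y')=\delta_C(y,y').
\]
As $\tau$ is invariant under cyclic permutations, $\tau$ and $T$ are $1$-Lipschitz under $\delta_C$ in each variable.

The next proposition shows that Hilbert's metric determines $T$ up to a universal constant. For the simplex, an exact duality formula for the least sum of distances to finitely many points was given by Lin and Yoshida \cite{LY}. The rescaling in the proof below is a three point instance of duality for the assignment problem.

\begin{proposition}\label{prop:three}
For all $x,y,z\in C^\circ$,
\[
T(x,y,z)\leq\inf_{w\in C^\circ}\big(\delta_C(w,x)+\delta_C(w,y)+\delta_C(w,z)\big)\leq T(x,y,z)+\log27.
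\]
\end{proposition}
\begin{proof}
For the first inequality, apply $M(a/b)\leq M(a/w)M(w/b)$ to each side of the triangle, in either orientation.

For the second we may assume that $\tau(x,y,z)\geq\tau(x,z,y)$. The intervals
\begin{gather*}
I_1:=\left[\frac{M(x/z)}{M(y/z)},\,M(x/y)\right],\qquad
I_2:=\left[\frac{M(y/x)}{M(z/x)},\,M(y/z)\right],\\
I_3:=\left[\frac{M(z/y)}{M(x/y)},\,M(z/x)\right]
\end{gather*}
are nonempty by (\ref{eq:tri}). The product of their left endpoints is $e^{\tau(x,z,y)-\tau(x,y,z)}\leq1$. The product of their right endpoints is at least $M(x/x)=1$. So there are $t_i\in I_i$ with $t_1t_2t_3=1$.

Replacing $(x,y,z)$ by $(x,t_1y,t_1t_2z)$ replaces each $I_i$ by $t_i^{-1}I_i$. We may therefore assume that all three intervals contain $1$, that is,
\begin{gather*}
M(x/y)\geq\max\{1,M(z/y)\},\qquad M(y/z)\geq\max\{1,M(x/z)\},\\
M(z/x)\geq\max\{1,M(y/x)\}.
\end{gather*}
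Then $w:=x+y+z$ satisfies
\[
y\leq w\leq3M(x/y)\,y,\qquad z\leq w\leq3M(y/z)\,z,\qquad x\leq w\leq3M(z/x)\,x.
\]
Hence $\delta_C(w,y)+\delta_C(w,z)+\delta_C(w,x)\leq\tau(x,y,z)+\log27$.
\end{proof}

\begin{corollary}\label{cor:three}
If $f\colon\Sigma\to\Sigma$ is nonexpansive under $\delta_C$, then for all $x,y,z\in\Sigma$ and $k\geq0$,
\[
T(f^k(x),f^k(y),f^k(z))\leq T(x,y,z)+\log27.
\]
\end{corollary}
\begin{proof}
The infimum in Proposition \ref{prop:three} can be taken over $w\in\Sigma$. It does not increase when $f^k$ is applied to $x,y,z$, since $w$ can be replaced by $f^k(w)$.
\end{proof}

It will be important that the constant does not depend on $k$.

\section{Denjoy--Wolff theorems for Hilbert's metric}\label{sec:H}

Let $f\colon\Sigma\to\Sigma$ be as in Theorem \ref{thm:H}. Fix $u\in\Sigma$ and normalise its orbit by
\[
x_n:=\frac{f^n(u)}{M(f^n(u)/u)}.
\]
Then $x_0=u$, $M(x_n/u)=1$, and $a_n:=\delta_C(u,x_n)=\log M(u/x_n)$. Write $p_n:=p_{x_n}$, and for $x\in C^\circ$ put
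\[
F_n(x):=\log p_n(x),\qquad R_n(x):=\log M(x_n/x),\qquad h_n(x):=\delta_C(x,x_n)-a_n.
\]
Thus $h_n=F_n+R_n$, which is the splitting into Funk and reverse Funk parts used by Walsh \cite{Wa}. Since $1=M(x_n/u)\leq M(x_n/x_k)M(x_k/u)=M(x_n/x_k)$, we have
\begin{equation}\label{eq:hF}
F_n(x_k)\leq h_n(x_k)\qquad\text{for all }n,k\geq0.
\end{equation}
The definitions also give
\begin{equation}\label{eq:cross}
F_m(x)+R_n(x)=\tau(x,x_m,x_n)-\tau(u,x_m,x_n).
\end{equation}

Let $\mathcal A$ be the set of nonzero points of $\partial C$ that belong to $\omega(y;f)$ for some $y\in\Sigma$.

\begin{definition}
A point $\zeta\in C$ is \emph{null} if $\inf_n p_n(\zeta)=0$.
\end{definition}

A null point lies in $\partial C$, because $u\leq\beta\zeta$ implies $p_n(\zeta)\geq1/\beta$ for all $n$. We shall prove that every finite sum of points of $\mathcal A$ is null.

\subsection{Accumulation points and averages}

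\begin{lemma}\label{lem:acc}
Each $\xi\in\mathcal A$ is null. Moreover, there is $K\geq1$ such that for every $\epsilon>0$ there are arbitrarily large $k$ with
\begin{equation}\label{eq:acc}
K^{-1}p_n(\xi)-\epsilon\leq p_n(x_k)\leq Kp_n(\xi)+\epsilon\qquad\text{for all }n\geq0.
\end{equation}
\end{lemma}
\begin{proof}
Let $y\in\Sigma$ and $y_i:=f^{k_i}(y)\to\xi$. By (\ref{eq:tri}) and the normalisation,
\[
M(y_i/x_{k_i})\geq\|y_i\|_u\qquad\text{and}\qquad M(x_{k_i}/y_i)\geq1/\|y_i\|_u.
\]
The product of the two left hand sides is at most $e^{\delta_C(y,u)}$, and $\|y_i\|_u\to\|\xi\|_u>0$. So both are bounded, and there is $K\geq1$ with
\[
K^{-1}y_i\leq x_{k_i}\leq Ky_i\qquad\text{for all }i.
\]
By Lemma \ref{lem:p}, (\ref{eq:acc}) holds for $k=k_i$ as soon as $K\|y_i-\xi\|_u\leq\epsilon$. Furthermore, $a_{k_i}\to\infty$ by (\ref{eq:blow}), and $p_{k_i}(x_{k_i})=e^{-a_{k_i}}$. Taking $n=k=k_i$ in (\ref{eq:acc}) shows that $p_{k_i}(\xi)\to0$.
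\end{proof}

When $\rho=0$, the errors in the next lemma become negligible for large $N$.

\begin{lemma}\label{lem:avg}
Let $m,n\geq0$, $N\geq1$ and $0\leq l\leq k$. Then
\begin{equation}\label{eq:avg1}
\frac1N\sum_{s=0}^{N-1}h_{n+s}(x_k)\leq\frac1N\sum_{s=0}^{N-1}h_{n+s}(x_l)+(k-l)\frac{a_N}N
\end{equation}
and
\begin{equation}\label{eq:avg2}
\frac1N\sum_{s=0}^{N-1}\big(T(x_l,x_{m+s},x_{n+s})-T(u,x_{m+s},x_{n+s})\big)\leq\log27+2l\,\frac{a_N}N.
\end{equation}
\end{lemma}
\begin{proof}
If a real sequence $(g_s)_s$ satisfies $|g_s-g_{s+N}|\leq B$ for all $s$, then for $j\geq0$,
\[
\sum_{s=0}^{N-1}g_s-\sum_{s=0}^{N-1}g_{s+j}=\sum_{s=0}^{j-1}(g_s-g_{s+N})\leq jB.
\]
For (\ref{eq:avg1}), take $g_s=\delta_C(x_k,x_{n+s})$ and $j=k-l$. Here $B=a_N$ is allowed by (\ref{eq:a}), and $g_{s+j}\leq\delta_C(x_l,x_{n+s})$ because $f$ is nonexpansive.

For (\ref{eq:avg2}), take $g_s=T(x_l,x_{m+s},x_{n+s})$ and $j=l$. Here $B=2a_N$ is allowed because $T$ is $1$-Lipschitz in each variable, and Corollary \ref{cor:three} gives $g_{s+l}\leq T(u,x_{m+s},x_{n+s})+\log27$.
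\end{proof}

\subsection{Escape rate zero}

The following proposition is the main step. Its proof ends by forcing an averaged horofunction to be arbitrarily negative on the orbit, in the spirit of Lins's argument for polytopes \cite{Li1}.

\begin{proposition}\label{prop:main}
Suppose that $\rho=0$. Let $\alpha,\beta\in C$ be null, and let $\xi,\eta\in\mathcal A$ satisfy $\xi\leq\alpha$ and $\eta\leq\beta$. Then at least one of $\alpha+\eta$ and $\beta+\xi$ is null.
\end{proposition}
\begin{proof}
Suppose not. Then there is $c>0$ such that
\begin{equation}\label{eq:c}
p_n(\alpha+\eta)\geq3c\quad\text{and}\quad p_n(\beta+\xi)\geq3c\qquad\text{for all }n\geq0.
\end{equation}
Call a sequence of pairs of nonnegative integers $(m_t,n_t)_t$ \emph{admissible} if $p_{m_t}(\alpha)\to0$ and $p_{n_t}(\beta)\to0$. Such sequences exist, as $\alpha$ and $\beta$ are null. By Lemma \ref{lem:p}(iii) and (\ref{eq:a}), if $(m_t,n_t)_t$ is admissible, then so is $(m_t+s,n_t+s)_t$ for each fixed $s\geq0$.

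\medskip\noindent
\emph{Step 1: choosing an orientation.} Put
\[
A(m,n):=\tau(u,x_m,x_n)-\tau(u,x_n,x_m).
\]
We claim that, possibly after interchanging $(\alpha,\xi)$ and $(\beta,\eta)$, there exist an admissible sequence and a constant $L\geq0$ such that for each $s\geq0$,
\begin{equation}\label{eq:orient}
A(m_t+s,n_t+s)\geq-L\qquad\text{for all sufficiently large }t.
\end{equation}

Suppose first that $A(m_t,n_t)\to+\infty$ for some admissible sequence. Since $\tau$ is $1$-Lipschitz in each variable, $|A(m+s,n+s)-A(m,n)|\leq4a_s$. So (\ref{eq:orient}) holds with $L=0$.

If there is no such sequence, then there are $\epsilon_0>0$ and $L\geq0$ such that $A(m,n)\leq L$ whenever $p_m(\alpha)\leq\epsilon_0$ and $p_n(\beta)\leq\epsilon_0$. For any admissible sequence and any $s$ we then have $A(m_t+s,n_t+s)\leq L$ for large $t$. As $A(n,m)=-A(m,n)$, this becomes (\ref{eq:orient}) after interchanging $(\alpha,\xi,m_t)$ and $(\beta,\eta,n_t)$. The hypotheses and (\ref{eq:c}) are unaffected by the interchange, so the claim is proved.

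\medskip\noindent
\emph{Step 2: choosing the times.} Let $K$ be a constant that works in Lemma \ref{lem:acc} for both $\xi$ and $\eta$, and put $\gamma:=c/K$. The numbers $\gamma$ and $L$ are now fixed. Let $0<\epsilon<\gamma$, and make the following choices in order.
\begin{enumerate}[(1)]
\item Choose $l$ such that (\ref{eq:acc}) holds for $\eta$ and $x_l$.
\item Choose $k>l$ such that (\ref{eq:acc}) holds for $\xi$ and $x_k$.
\item Choose $N$ such that $2k\,a_N/N\leq1$. This is possible because $\rho=0$.
\item Choose $t$ so large that $m:=m_t$ and $n:=n_t$ satisfy, for all $0\leq s<N$,
\[
A(m+s,n+s)\geq-L,\qquad p_{m+s}(\alpha)\leq c,\qquad p_{n+s}(\beta)\leq\epsilon/K.
\]
\end{enumerate}
Note that $\epsilon/K<c$. By (\ref{eq:c}) and subadditivity, $p_{m+s}(\eta)\geq2c$ and $p_{n+s}(\xi)\geq2c$. Also $p_{n+s}(\eta)\leq\epsilon/K$, since $\eta\leq\beta$. So (\ref{eq:acc}) gives, for $0\leq s<N$,
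\begin{equation}\label{eq:three}
F_{m+s}(x_l)\geq\log\gamma,\qquad F_{n+s}(x_k)\geq\log\gamma,\qquad F_{n+s}(x_l)\leq\log(2\epsilon).
\end{equation}

\medskip\noindent
\emph{Step 3: the contradiction.} For $0\leq s<N$ the bound on $A$ implies that
\[
T(u,x_{m+s},x_{n+s})\leq\tau(u,x_{m+s},x_{n+s})+L.
\]
Since $\tau\leq T$, it follows from (\ref{eq:cross}) that
\[
F_{m+s}(x_l)+R_{n+s}(x_l)\leq T(x_l,x_{m+s},x_{n+s})-T(u,x_{m+s},x_{n+s})+L.
\]
Average over $s$, and use (\ref{eq:avg2}) and the first inequality in (\ref{eq:three}), to get
\[
\frac1N\sum_{s=0}^{N-1}R_{n+s}(x_l)\leq\log27+1+L-\log\gamma.
\]
Together with the third inequality in (\ref{eq:three}), this yields
\[
\frac1N\sum_{s=0}^{N-1}h_{n+s}(x_l)\leq\log(54\epsilon)+1+L-\log\gamma.
\]
On the other hand, the second inequality in (\ref{eq:three}), (\ref{eq:hF}) and (\ref{eq:avg1}) give
\[
\log\gamma\leq\frac1N\sum_{s=0}^{N-1}h_{n+s}(x_k)\leq\frac1N\sum_{s=0}^{N-1}h_{n+s}(x_l)+1.
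\]
Hence $\gamma^2\leq54\,e^{L+2}\epsilon$. As $\epsilon\in(0,\gamma)$ was arbitrary, this is impossible.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:H}]
Let $\xi_1,\ldots,\xi_r\in\mathcal A$. We first show that $\xi_1+\cdots+\xi_r$ is null.

Suppose that $\rho>0$, and let $\mathcal N$ be as in Lemma \ref{lem:record}. By (\ref{eq:hF}), $p_n(x_k)\leq e^{-\rho k/2}$ for $n\in\mathcal N$ and $k\leq n$. Given $\xi\in\mathcal A$ and $\epsilon>0$, choose $k$ as in Lemma \ref{lem:acc} with $e^{-\rho k/2}\leq\epsilon$. Then $p_n(\xi)\leq2K\epsilon$ for all $n\in\mathcal N$ with $n\geq k$. So $p_n(\xi)\to0$ along $\mathcal N$ for every $\xi\in\mathcal A$, and the sum is null by subadditivity.

Suppose that $\rho=0$. Call $I\subseteq\{1,\ldots,r\}$ null if $\xi_I:=\sum_{i\in I}\xi_i$ is null. Singletons are null by Lemma \ref{lem:acc}. Let $I$ be a maximal null set, and suppose that there is an index $j\notin I$. Let $J$ be a maximal null set containing $j$. As $I$ is maximal and $I\neq J$, there is $i\in I\setminus J$. Apply Proposition \ref{prop:main} with $\alpha=\xi_I$, $\beta=\xi_J$, $\xi=\xi_i$ and $\eta=\xi_j$. It shows that $I\cup\{j\}$ or $J\cup\{i\}$ is null, contrary to maximality. Hence $I=\{1,\ldots,r\}$.

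Every convex combination of $0,\xi_1,\ldots,\xi_r$ is dominated by $\xi_1+\cdots+\xi_r$, and is therefore null as well. So the convex hull of $\mathcal A\cup\{0\}$ is disjoint from the open convex set $C^\circ$. By the Hahn--Banach theorem there are a continuous linear functional $\phi\neq0$ and $b\in\R$ such that $\phi\leq b$ on $\mathcal A\cup\{0\}$ and $\phi>b$ on $C^\circ$. Since $0\in\overline{C^\circ}=C$, we have $b=0$. Thus $\phi\in C^*$, and $\phi$ vanishes on $\mathcal A$.
\end{proof}

Combining Theorem \ref{thm:H} with Lemma \ref{lem:escape} gives the following Denjoy--Wolff theorem.

\begin{corollary}\label{cor:H}
Let $f\colon\Sigma\to\Sigma$ be fixed point free and nonexpansive under $\delta_C$, and suppose that (a) or (b) of Lemma \ref{lem:escape} holds. Then there exists $\phi\in C^*\setminus\{0\}$ such that $\omega(x;f)$ lies in the convex set $C\cap\ker\phi\subseteq\partial C$ for all $x\in\Sigma$.
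\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:KN}]
Apply Corollary \ref{cor:H} to the cone $C\subseteq\R^{n+1}$ generated by $\overline D\times\{1\}$ and the section $\Sigma=D\times\{1\}$. The set $\{\xi\in\overline D\colon\phi(\xi,1)=0\}$ is a convex subset of $\partial D$ that contains every $\omega(x;f)$.
\end{proof}

\section{An orbit that neither stays bounded nor tends to infinity}\label{sec:ex}

Let $C$ be finite dimensional and let $g\colon C^\circ\to C^\circ$ be order-preserving and homogeneous. Its spectral radius is $r_{C^\circ}(g)=\lim_n\|g^n(u)\|^{1/n}$, for any $u\in C^\circ$. In \cite[Section 1]{LLNW} it is conjectured that if $r_{C^\circ}(g)=1$, then no orbit of $g$ is unbounded in norm and also has an accumulation point in $\partial C$. This is proved there for polyhedral cones. It would have made the growth hypothesis of \cite[Theorem 1.2]{LLNW} redundant. We obtain a counterexample by perturbing the parabolic mapping considered in \cite[Section 6]{LLNW}.

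\begin{theorem}\label{thm:ex}
Let $C$ be the cone of positive semidefinite real $2\times2$ matrices. There is an order-preserving homogeneous mapping $g\colon C^\circ\to C^\circ$ with $r_{C^\circ}(g)=1$ such that every orbit of $g$ is unbounded in norm and has an accumulation point in $\partial C$.
\end{theorem}
\begin{proof}
Let $\theta\colon(0,\infty)\to(0,\infty)$ be nondecreasing, with $\theta(t)/t$ nonincreasing. Then $(a,s)\mapsto a\,\theta(s/a)$ is homogeneous and nondecreasing in each variable. For $A=\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)\in C^\circ$, the Schur complement
\[
s(A):=c-b^2/a=\min_{t\in\R}\,(at^2+2bt+c)
\]
is positive, homogeneous and order-preserving. Hence
\[
G(A):=\begin{pmatrix}1&0\\1&1\end{pmatrix}A\begin{pmatrix}1&1\\0&1\end{pmatrix}+a\,\theta\big(s(A)/a\big)\begin{pmatrix}0&0\\0&1\end{pmatrix}
\]
defines an order-preserving homogeneous mapping on $C^\circ$. Matrix inversion reverses the order, so $g(A):=G(A^{-1})^{-1}$ is also order-preserving and homogeneous. Let $s_0:=1$ and $s_{n+1}:=s_n+\theta(s_n)$. By induction,
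\[
G^n(I)=\begin{pmatrix}1&n\\n&n^2+s_n\end{pmatrix},\qquad\text{so that}\qquad
g^n(I)=\frac1{s_n}\begin{pmatrix}n^2+s_n&-n\\-n&1\end{pmatrix}.
\]

We now choose $\theta$. Put $\theta=1$ on $(0,1]$ and $N_1:=0$. Suppose that $\theta$ has been defined on $(0,\sigma]$, where $\sigma=s_{N_j}$.
\begin{itemize}
\item If $j$ is odd, continue it by $\theta(t):=\theta(\sigma)$. Then $s_n$ grows linearly, and we stop at $t=s_{N_{j+1}}$ for some $N_{j+1}>N_j$ with $s_{N_{j+1}}\leq N_{j+1}^2/j$.
\item If $j$ is even, continue it by $\theta(t):=t\,\theta(\sigma)/\sigma$. Then $s_n$ grows geometrically, and we stop at $t=s_{N_{j+1}}$ for some $N_{j+1}>N_j$ with $s_{N_{j+1}}\geq jN_{j+1}^2$.
\end{itemize}
As $s_n\geq n+1$, this defines $\theta$ on $(0,\infty)$. It has the two required monotonicity properties, and
\[
\liminf_{n\to\infty}s_n/n^2=0,\qquad\limsup_{n\to\infty}s_n/n^2=\infty.
\]

The trace of $g^n(I)$ is $1+(n^2+1)/s_n$. It lies between $1$ and $n^2+2$, so $r_{C^\circ}(g)=1$, and it is unbounded. Along a subsequence with $s_n/n^2\to\infty$ we have $g^n(I)\to\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)\in\partial C$.

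Finally, each $A\in C^\circ$ satisfies $\lambda^{-1}I\leq A\leq\lambda I$ for some $\lambda\geq1$, and then $\lambda^{-1}g^n(I)\leq g^n(A)\leq\lambda g^n(I)$ for all $n$. So the orbit of $A$ is also unbounded and has an accumulation point in $\partial C$.
\end{proof}

The mapping $g$ has no fixed point and is nonexpansive under $d_C$. It satisfies the hypotheses of neither Theorem 1.2 nor Theorem 1.3 of \cite{LLNW}, whereas Theorem \ref{thm:T} applies to $g$ and Theorem \ref{thm:KN} applies to its rescaling.

\end{document}
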